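# The Bergman projection of a domain of finite type need not be bounded on $L^p$

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper concerns the behavior of the Bergman projection outside $L^2$. Let $\Omega$ be a smoothly bounded pseudoconvex domain of finite type in $\mathbf C^n$, and let $P$ be the orthogonal projection of $L^2(\Omega)$ onto the subspace $A^2(\Omega)$ of holomorphic functions. By Catlin's subelliptic estimates [C], $P$ preserves every $L^2$ Sobolev space. On the way to their positivity theorem for bihomogeneous polynomials, Catlin and D'Angelo [CD] established further properties of $P$. Its commutators with operators of order zero are compact, its kernel has only a power singularity, and it becomes compact when the kernel is multiplied by a smooth function vanishing on the boundary diagonal. In these respects $P$ resembles a singular integral operator. One therefore wants to know whether it is also bounded on $L^p$ for $1<p<\infty$, and on Hölder spaces.

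Such estimates hold on strongly pseudoconvex domains [PS]. They also hold on domains of finite type that lie in $\mathbf C^2$ [NRSW], are convex [MS], or have a locally diagonalizable Levi form [ChD]. The $L^p$ estimates fail on worm domains [BS] and on various nonsmooth domains [Z1, EM, BCEM]. To our knowledge the general case of finite type has remained open; see [Z2] for a survey. We show that the answer is negative in every dimension $n\ge3$, and we find an algebraic obstruction that explains the failure.

Throughout, $n=m+1\geq 3$, and points are written $(z,w)\in\mathbf C^m\times\mathbf C$. For an integer $d\ge2$ put
$$\Omega_{n,d}=\Big\{|w|^2+\sum_{j<m}|z_jz_m^d|^2+\sum_{j\le m}|z_j|^{2d^2}<1\Big\}.$$
The simplest of these domains is $\Omega_{3,2}=\{|w|^2+|z_1z_2^2|^2+|z_1|^8+|z_2|^8<1\}$.

**Theorem 1.** *Each $\Omega_{n,d}$ is a smoothly bounded pseudoconvex circled domain of finite type. Neither its Bergman projection nor its Szegő projection is bounded on $L^p$ for any $p\ne2$.*

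Our main result is local and requires no symmetry. Let $f=(f_1,\dots,f_\nu)$ be a holomorphic germ with an isolated zero at $0\in\mathbf C^m$. We say that $\Omega$ is *modeled on $f$* at a boundary point $\xi$ if there are holomorphic coordinates $(z,w)$ centered at $\xi$, and positive constants $c,C$, such that near $\xi$
$$\{\mathrm{Re}\,w+C(\|f(z)\|^2+|w|^2)<0\}\subset\Omega\subset\{\mathrm{Re}\,w+c\|f(z)\|^2<0\}.\tag{1}$$
A domain of finite type defined by a squared norm, $\|F\|^2<1$ with $F$ holomorphic, has such a model at every boundary point.

The ideal generated by $f$ has finitely many Rees valuations. The *slope* of such a valuation is its log discrepancy divided by its value on the ideal; Section I recalls these notions. We write $W^{s,p}$ for the usual Sobolev spaces. For nonintegral $s$, $W^{s,\infty}$ means the Hölder space.

**Theorem 2.** *Let $\Omega$ be a smoothly bounded pseudoconvex domain, modeled on $f$ at some boundary point. If $P$ is bounded on $L^p(\Omega)$ for one $p\ne2$, then all slopes of $f$ are equal. More precisely, let $a<b$ be consecutive slopes, and suppose that*
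$$2<p\le\infty,\qquad s\ge0,\qquad 0\le\sigma<(b-a)\Big(\frac12-\frac1p\Big).$$
*Then $P$ does not map $W^{s+\sigma,p}(\Omega)$ into $W^{s,p}(\Omega)$.*

For a monomial ideal, equality of the slopes means that the diagonal meets every compact facet of the Newton polyhedron. Thus the necessary condition is quite restrictive. The next result measures how severe the failure can be.

**Theorem 3.** *Each of the following holds on $\Omega_{n,d}$ for all sufficiently large $d$.*

1. *Given $0\le\kappa<n-2$: $P$ does not map $W^{s+\kappa(1/2-1/p),p}$ into $W^{s,p}$ for any $s\ge0$ and $2<p\le\infty$.*
2. *Given $2(n-1)/(n-2)<q<\infty$: some function continuous on the closure has its Bergman projection outside $L^q$.*
3. *Given $2<p<\infty$ and $n=3$: the commutator $[P,\bar z_1]$ is unbounded on $L^p$.*

By part 1, a Hölder continuous function on a domain of finite type in $\mathbf C^3$ can have an unbounded Bergman projection. By part 3, the compact operators of [CD] need not even be bounded on $L^p$. A related argument rules out every solution operator for $\bar\partial$.

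**Theorem 4.** *For each $2<p<\infty$ there is a bounded pseudoconvex domain $D\subset\mathbf C^3$ of finite type, with smooth real algebraic boundary, and a $\bar\partial$-closed $(0,1)$ form $\Phi$ with coefficients in $L^p(D)$, such that $\bar\partial U=\Phi$ has no solution in $L^p(D)$.*

Fornaess and Sibony [FS] found such failures on smooth domains of infinite type. The closest earlier work is that of Du [Du], who recently disproved sup-norm estimates for $\bar\partial$ on real analytic domains of finite type. Theorem 4 extends that failure to every $p>2$. Its proof, like Du's, follows a coefficient along a singular curve. Testing $P$ on monomials is a familiar device on Reinhardt domains [Z1, EM, BCEM], and our examples are relatives of Herbort's domain [He]. The new idea in Theorem 2 is to represent one linear functional in two places of very different volume, by means of the residue theorem.

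Sections I and II prove Theorem 2. Section III treats monomial domains; it contains an elementary proof of Theorem 1 that can be read first. Section IV proves Theorem 4. We do not prove a converse to Theorem 2, and the exact range of $p$ when the slopes agree is left open.

## I. Needed facts about residues

We write $A\lesssim B$ when $A\le CB$ with $C$ independent of the small parameters, and $A\approx B$ when also $B\lesssim A$.

Condition (1) depends only on the ideal generated by $f$, and this ideal contains a power of the maximal ideal. We may therefore assume that the $f_j$ are polynomials and include all monomials of some degree. The sets $\{\|f\|\le\epsilon\}$ then shrink to the origin.

Let $\pi:Y\to\mathbf C^m$ be a projective log resolution of the ideal that is an isomorphism off the origin. The reduced divisor $E=\pi^{-1}(0)=\sum E_i$ is connected and has simple normal crossings. The $f_j\circ\pi$ generate $\mathcal O(-Z)$, where $Z=\sum N_iE_i$ and each $N_i\geq1$. Let $A_i-1$ be the order of $\pi^*dz$ along $E_i$, where $dz=dz_1\wedge\dots\wedge dz_m$.

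The component $E_i$ is a *Rees divisor* if the map $[f_1:\dots:f_\nu]$ is generically finite on it. These components correspond to the exceptional divisors of the normalized blow-up, hence to the Rees valuations [SH, Chapter 10]. The *slopes* of $f$ are the numbers $A_i/N_i$ for the Rees divisors.

Choose general linear combinations $h_1,\dots,h_m$ of the $f_j$, and regard them also as sections of $\mathcal O(-Z)$. By Bertini's theorem, $h_1,\dots,h_{m-1}$ cut out a smooth curve $X\subset Y$. This curve meets $E$ transversally, at smooth points of $E$, and it meets exactly the Rees divisors. Let $S=X\cap E$. The section $h_m$ does not vanish on the finite set $S$, so $h=(h_1,\dots,h_m)$ has an isolated zero at the origin. Let $J$ be its Jacobian determinant.

Take $y\in S\cap E_i$, and write $N=N_i$, $A=A_i$ and $a_y=A/N$. There are coordinates $(u,v_1,\dots,v_{m-1})$ centered at $y$ in which
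$$h_m=u^N,\qquad h_j=u^Nv_j\quad(j<m),\qquad \pi^*dz=(\text{unit})\,u^{A-1}du\wedge dv .$$
We fix disjoint charts $V_y=\{|u|<r_0,\ \|v\|<2c_0\}$ of this kind, and identify $V_y\setminus E$ with its image in $\mathbf C^m$. On this set $h$ is an unramified $N$-sheeted covering of its image, and
$$\|f\|\approx|h_m|,\qquad |J|\approx|u|^{mN-A}=|h_m|^{m-a_y}.\tag{2}$$
For a holomorphic germ $g$ at the origin define
$$R_y(g)=\mathrm{Res}_y\Big(\frac{g\,dh_m}{J}\Big|_X\Big).$$
This number depends only on a fixed finite jet of $g$.

**Lemma 1.** *For every germ $g$ we have $\sum_{y\in S}R_y(g)=0$.*

Proof. The trace $H(t)=\sum_{h(z)=t}g(z)/J(z)$ of the form $g\,dz$ under the finite germ $h$ extends holomorphically to a neighborhood of $0$; see [GH, Chapter 5]. For small $t_m\neq0$, the fiber over $(0,t_m)$ consists of points of $X$ in the charts $V_y$. Hence the sum of the residues is $\frac1{2\pi i}\oint H(0,t_m)\,dt_m=0$. ♠

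The next lemma says that there is no other relation, even among functions that are as small as a nonzero residue permits. We use the local vanishing theorem [L, Section 9.4]. Since $\mathbf C^m$ is affine, it states that
$$H^j\big(Y,K_Y-\lfloor cZ\rfloor\big)=0\qquad\text{for all }j\ge1\text{ and all rational }c>0.\tag{3}$$

**Lemma 2.** *Let $(r_y)_{y\in S}$ be complex numbers with sum zero. There is a polynomial $g$ such that $R_y(g)=r_y$ for each $y$, and such that for each $0<\eta<1$*
$$\int_{\|f\|^2<\tau}|g|^2\,dV\le C_\eta\,\tau^{m-1-\eta}\qquad(0<\tau\le1).\tag{4}$$

Proof. Put $\mathcal F_l=\mathcal O(K_Y+E-lZ)$. For an integer $l\ge1$ and $c$ slightly less than $l$ we have $\lfloor cZ\rfloor=lZ-E$. By (3), $\mathcal F_l$ has no higher cohomology. Taking $c$ small shows the same for $K_Y$. The sequence $0\to K_Y\to\mathcal F_0\to\omega_E\to0$ and duality now give
$$H^{m-1}(Y,\mathcal F_0)\cong H^{m-1}(E,\omega_E)\cong H^0(E,\mathcal O_E)^*=\mathbf C,$$
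because $E$ is reduced, connected and projective.

The Koszul complex of $h_1,\dots,h_{m-1}$ resolves $\mathcal F_{m-1}|_X$. Its $j$-th term is a sum of $\binom{m-1}{j}$ copies of $\mathcal F_{m-1-j}$. Therefore the cokernel of
$$H^0(Y,\mathcal F_{m-1})\to H^0(X,\mathcal F_{m-1}|_X)\tag{5}$$
has dimension at most
$$\sum_{j=1}^{m-1}\binom{m-1}{j}\dim H^j(Y,\mathcal F_{m-1-j})=1.$$

A section of $\mathcal F_{m-1}$ is a regular $m$-form on $\mathbf C^m\setminus0$. Since $m\ge2$, it equals $g\,dz$ for a polynomial $g$, and
$$\mathrm{ord}_{E_i}\,g+A_i\ge(m-1)N_i\qquad\text{for all }i.\tag{6}$$
Adjunction identifies $\mathcal F_{m-1}|_X$ with the sheaf of one-forms on $X$ having at most simple poles on $S$. Under this identification (5) sends $g\,dz$ to $\pm g\,dh_m/J$.

The curve $X$ is finite over $\mathbf C^m$ and hence affine. Thus its one-forms with simple poles on $S$ have arbitrary residues. It follows that the vectors $(R_y(g))$, with $g$ satisfying (6), form a subspace of $\mathbf C^S$ of codimension at most one. By Lemma 1 this subspace is the hyperplane $\sum r_y=0$.

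Finally, pull back $|g|^2\|f\|^{-2(m-1-\eta)}dV$ to $Y$. By (6), the exponent of the modulus of a local equation for $E_i$ is at least $-2+2\eta N_i>-2$. This measure is therefore locally finite, and (4) follows. ♠

We next represent each residue by a smooth density.

**Lemma 3.** *For $y\in S$ and small $\epsilon>0$ there is $\rho_y\in C_0^\infty(\mathbf C^m)$, supported in $\{\|f\|<C\epsilon\}$, such that*
$$R_y(g)=\int g\,\rho_y\,dV$$
*whenever $g$ is holomorphic on that set. Here $C$ is independent of $\epsilon$. For $1\le p\le\infty$ and $j\ge0$,*
$$\|\nabla^j\rho_y\|_{L^p}\lesssim\epsilon^{\,1-m-j-a_y(1-2/p)}.\tag{7}$$

Proof. Write $t=(t',t_m)$. Let $\vartheta_1(t')$ and $\vartheta_2(t_m)$ be smooth radial functions of integral one, compactly supported in $\|t'\|<c_0$ and in $1<|t_m|<2$ respectively. Put $\Theta(t)=t_m\vartheta_1(t')\vartheta_2(t_m)$ and
$$\rho_y=\epsilon^{1-2m}\,\bar J\,\Theta(h/\epsilon)\quad\text{on }V_y\setminus E,$$
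with $\rho_y=0$ elsewhere. The support is a compact subset of $V_y\setminus E$, so $\rho_y$ is smooth.

Let $H_y(t)$ be the sum of $g/J$ over the $N$ sheets of $h$ in this chart. Changing variables gives
$$\int g\rho_y\,dV=\epsilon^{1-2m}\int H_y(t)\,\Theta(t/\epsilon)\,dV(t).$$
By the mean value property, the right side is the coefficient of $t_m^{-1}$ in the Laurent series of $H_y(0,t_m)$. That coefficient is $R_y(g)$.

By (2) we have $|\rho_y|\lesssim\epsilon^{1-m-a_y}$, and the support has volume $\lesssim\epsilon^{2m}\epsilon^{-2(m-a_y)}=\epsilon^{2a_y}$. This proves (7) for $j=0$. Near a point of the support, $J$ is a holomorphic function of $t=h(z)$ on a ball of radius comparable to $\epsilon$, and (2) holds on that ball. The derivatives of $h$ are bounded. By Cauchy's estimates and the chain rule, each derivative of $\rho_y$ costs a factor $O(\epsilon^{-1})$. ♠

## II. Proof of the main theorem

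We first check the claim made after (1). Let $\Omega$ be of finite type, with defining function $\|F\|^2-1$ near $\xi$. After a unitary map we have $F=(F_1,F')$ with $F(\xi)=(1,0)$. Then $dF_1(\xi)\ne0$, and we take $w=F_1-1$ as a coordinate. Put $f(z)=F'(z,0)$. We have
$$\|F\|^2-1=2\,\mathrm{Re}\,w+|w|^2+\|F'\|^2,\qquad |w|^2+\|F'\|^2\approx|w|^2+\|f\|^2,$$
and (1) follows. The variety $\{w=0,\ f=0\}$ lies in the boundary, so the zero of $f$ is isolated.

**Proof of Theorem 2.** It suffices to prove the second statement. The first follows from the case $s=\sigma=0$ and the self-adjointness of $P$.

Put $\theta=\frac12-\frac1p$, let $p'$ be the conjugate exponent, and fix an integer $l>s+\sigma$. Suppose that $P$ maps $W^{s+\sigma,p}$ into $W^{s,p}$. By the closed graph theorem it does so boundedly. We will estimate the norm of one functional on $A^2(\Omega)$ from above and from below, and reach a contradiction.

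*The functional.* Let $S_+=\{y\in S:a_y\ge b\}$ and $S_-=\{y\in S:a_y\le a\}$. Both sets are nonempty, and their union is $S$. For small $\delta>0$, use the coordinates in (1) to define
$$\lambda(G)=(-\delta)^l\sum_{y\in S_+}R_y\big(\partial_w^lG(\cdot,-\delta)\big)=-(-\delta)^l\sum_{y\in S_-}R_y\big(\partial_w^lG(\cdot,-\delta)\big).\tag{8}$$
The two expressions agree by Lemma 1.

Apply Lemma 3 with $\epsilon=c_1\delta^{1/2}$. If $c_1$ is a small constant, then (1) shows that
$$\{\|f(z)\|\le C\epsilon,\ |w+\delta|\le\delta/2\}\subset\Omega$$
for all small $\delta$. Let $\beta$ be a smooth radial function of integral one supported in $|w|<1/2$, and put $\beta_\delta(w)=\delta^{-2}\beta(1+w/\delta)$. Let $\mu$ be the smooth positive density of Euclidean volume in the coordinates $(z,w)$. Define $\psi_\pm\in C_0^\infty(\Omega)$ by
$$\overline{\psi_\pm}=\pm\,\mu^{-1}\,\delta^l\,\partial_w^l\beta_\delta(w)\sum_{y\in S_\pm}\rho_y(z).$$
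Integration by parts in $w$, the mean value property and (8) give
$$\lambda(G)=\langle G,\psi_+\rangle=\langle G,\psi_-\rangle\qquad(G\in A^2(\Omega)).$$
Hence $P\psi_+=P\psi_-$, and the norm of $\lambda$ on $A^2(\Omega)$ satisfies
$$\|\lambda\|^2=\langle P\psi_-,\psi_+\rangle.\tag{9}$$

*The upper bound.* Put
$$B_-=\delta^{-(m+1)/2-(a+2)\theta},\qquad B_+=\delta^{-(m+1)/2+(b+2)\theta}.$$
The $L^p$ norm of $\delta^l\partial_w^l\beta_\delta$ is comparable to $\delta^{-1-2\theta}$, and its $L^{p'}$ norm is comparable to $\delta^{-1+2\theta}$. Since $a_y\le a$ on $S_-$, estimate (7) gives $\|\psi_-\|_{W^{j,p}}\lesssim\delta^{-j}B_-$ for each integer $j\geq0$. By interpolation,
$$\|\psi_-\|_{W^{s+\sigma,p}}\lesssim\delta^{-s-\sigma}B_-.\tag{10}$$

Since $a_y\ge b$ on $S_+$, estimate (7) with exponent $p'$ gives $|\langle G,\psi_+\rangle|\lesssim B_+\|G\|_{L^p}$ for all $G\in L^p$. Integrating by parts $l$ times in $w$ gives $|\langle G,\psi_+\rangle|\lesssim\delta^lB_+\|G\|_{W^{l,p}}$. Interpolating again, we obtain
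$$|\langle G,\psi_+\rangle|\lesssim\delta^sB_+\|G\|_{W^{s,p}}.\tag{11}$$
Now combine (9), (10), (11) and the assumed boundedness of $P$. The result is
$$\|\lambda\|^2\lesssim\delta^{-\sigma}B_+B_-=\delta^{-(m+1)+(b-a)\theta-\sigma}.\tag{12}$$

*The lower bound.* By Lemma 2 there is a polynomial $g$ that satisfies (4) and has $\sum_{y\in S_+}R_y(g)=1$. Fix a small neighborhood $\mathcal U$ of $\xi$. On $\Omega\cap\mathcal U$ put
$$G_0(z,w)=g(z)\Big(\frac{\delta}{\delta-w}\Big)^{m+1}.$$
Then $\lambda(G_0)$ is a nonzero constant independent of $\delta$. On $\Omega\cap\mathcal U$ we have $\mathrm{Re}\,w<0$ and $c\|f(z)\|^2<|w|$. Integrating first in $z$ and using (4), we find
$$\int_{\Omega\cap\mathcal U}|G_0|^2\,dV\lesssim\int_{\mathrm{Re}\,w<0}\frac{\delta^{2m+2}\,|w|^{m-1-\eta}}{|\delta-w|^{2m+2}}\,dA(w)\lesssim\delta^{m+1-\eta}.$$

It remains to make $G_0$ global. The functional $\lambda$ depends only on the jet of some fixed order $l'$ at the point $\xi_\delta=(0,-\delta)$. Let $\chi\in C_0^\infty(\mathcal U)$ equal one near $\xi$. By Hörmander's theorem [Ho, Theorem 4.4.2], we can solve $\bar\partial G_1=G_0\bar\partial\chi$ on $\Omega$ with estimates for the plurisubharmonic weight $2(n+l')\log\|\zeta-\xi_\delta\|$.

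Uniformly in $\delta$, this weight is bounded above on $\Omega$ and bounded on the support of $\bar\partial\chi$. Hence $\|G_1\|_{L^2(\Omega)}\lesssim\|G_0\|_{L^2(\Omega\cap\mathcal U)}$. Moreover $G_1$ is holomorphic near $\xi_\delta$ and vanishes there to order greater than $l'$. Thus $G=\chi G_0-G_1$ lies in $A^2(\Omega)$ and $\lambda(G)=\lambda(G_0)$. We conclude that
$$\|\lambda\|^2\gtrsim\delta^{-(m+1)+\eta}\tag{13}$$
for every $0<\eta<1$.

Choose $\eta<(b-a)\theta-\sigma$. Then (12) and (13) contradict each other as $\delta\to0$. ♠

## III. Interpretation in terms of Newton polyhedra

Let $\Gamma$ be a finite set of nonzero multi-indices that includes a pure power of each variable. Put
$$\phi(z)=\sum_{\gamma\in\Gamma}|z^\gamma|^2,\qquad\Omega=\{|w|^2+\phi(z)<1\}.$$
The defining function is plurisubharmonic, and its radial derivative is positive on the boundary. Thus $\Omega$ is smoothly bounded and pseudoconvex. It is of finite type because its boundary is compact and real analytic [DF]. At the point $(0,1)$ it is modeled on the monomials $z^\gamma$.

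Write $\mathbf 1=(1,\dots,1)$ and
$$Q=\{x\in\mathbf R^m:\gamma\cdot x\ge1\text{ for all }\gamma\in\Gamma\}.$$
The vertices of $Q$ correspond to the compact facets of the Newton polyhedron of $\Gamma$. The Rees valuations are the monomial valuations whose weights are proportional to these vertices [SH, Section 10.3], and the slope at a vertex $x$ is $\mathbf 1\cdot x$. All slopes equal $a$ exactly when the point $\mathbf 1/a$ lies on every compact facet. When $m=2$, Theorem 2 therefore says that one vertex of the Newton polygon off the axes and off the diagonal rules out every $p\ne2$.

On these domains the obstruction can be seen directly. For a vector $\beta$ with positive entries, let $e(\beta)$ be the minimum of $\beta\cdot x$ on $Q$. It is attained at a vertex.

**Lemma 4.** *Fix a multi-index $\alpha$ and $1\le p<\infty$. As $k\to\infty$,*
$$\|z^\alpha w^k\|_{L^p(\Omega)}=k^{-\frac1p-\frac12e(\alpha+\frac2p\mathbf 1)+o(1)}.$$

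Proof. For any function $\varphi(z)$, integration in $w$ gives
$$\int_\Omega|\varphi(z)w^k|^p\,dV=\frac{2\pi}{kp+2}\int_{\phi<1}|\varphi|^p(1-\phi)^{kp/2+1}\,dV(z).\tag{14}$$
Take $\varphi=z^\alpha$ and $\beta=p\alpha+2\cdot\mathbf 1$. We must show that the last integral is $k^{-e(\beta)/2+o(1)}$.

Let $x\in Q$ attain $e(\beta)$. On the polydisc $|z_j|\le k^{-x_j/2}$ we have $\phi\lesssim1/k$. This polydisc contributes $\gtrsim k^{-e(\beta)/2}$.

For the upper bound, let $0<\tau<e(\beta)/2$ and use $(1-\phi)^{kp/2}\lesssim(k\phi)^{-\tau}$. It suffices that $|z^\alpha|^p\phi^{-\tau}$ be integrable on the unit polydisc. With $|z_j|=\exp(-x_j)$, its integral is at most a constant times
$$\int_{x\ge0}\exp\Big(-\beta\cdot x+2\tau\min_{\gamma\in\Gamma}\gamma\cdot x\Big)\,dx.$$
This is finite because $\beta\cdot x\ge e(\beta)\min_\gamma\gamma\cdot x$ for $x\geq0$. ♠

Let $v$ be a monomial. Averaging over the torus against the character of $v$ is a contraction on every $L^q$. Composing this average with $P$ gives the operator $G\mapsto\langle G,v\rangle v/\|v\|_2^2$. Hence
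$$\|P\|_{L^p\to L^q}\ge\frac{\|v\|_{p'}\|v\|_q}{\|v\|_2^2}.\tag{15}$$
For $p=\infty$ the same bound holds for the restriction of $P$ to $C(\overline\Omega)$. The analogue of (15) holds for the Szegő projection, with norms taken in surface measure.

For $\Omega_{n,d}$, the polyhedron $Q$ is defined by $x_j\ge d^{-2}$ for $j\le m$ and $x_j+dx_m\ge1$ for $j<m$. At a vertex we must have $x_j=\max(d^{-2},1-dx_m)$ for $j<m$. There are therefore exactly two vertices,
$$(d^{-2},\dots,d^{-2},\ d^{-1}-d^{-3})\qquad\text{and}\qquad(1-d^{-1},\dots,1-d^{-1},\ d^{-2}).$$
Call their coordinate sums $a$ and $b$ respectively. Then
$$b-a=(1-d^{-1}-d^{-2})(m-1-d^{-1})>0.\tag{16}$$
As $d\to\infty$, we have $a\to0$ and $b\to m-1=n-2$. For $\Omega_{3,2}$ we have $a=5/8$ and $b=3/4$.

**Proof of Theorem 1.** The geometric assertions were checked above. Let $v=z^\alpha w^k$, where $z^\alpha=z_m^{(m-1)d-1}$. Both vertices satisfy $x_j+dx_m=1$ for $j<m$, so $(\alpha+\mathbf 1)\cdot x=m-1$ at both. Therefore
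$$e(\alpha+t\mathbf 1)=m-1+\min\{(t-1)a,\ (t-1)b\}.\tag{17}$$
This function of $t$ has a corner at $t=1$, which corresponds to $p=2$. For $2<p<\infty$, Lemma 4 gives
$$\frac{\|v\|_{p'}\|v\|_p}{\|v\|_2^2}=k^{(b-a)(\frac12-\frac1p)+o(1)}.\tag{18}$$
This tends to infinity. By (15), $P$ is unbounded on $L^p$ and on $L^{p'}$. Interpolation with $L^2$ excludes the exponents $1$ and $\infty$.

For the Szegő projection, apply the divergence theorem to $|v|^p$ times the radial vector field. That field is transverse to the boundary, so
$$\int_{b\Omega}|v|^p\approx k\int_\Omega|v|^p.$$
Since $1/p+1/p'=1$, the ratio in (18) changes only by a bounded factor when boundary norms are used. ♠

**Proof of Theorem 3.** Part 1 follows from Theorem 2 and (16).

For part 2, take the same monomial $v$. By Lemma 4 and (17),
$$\frac{\|v\|_1\|v\|_q}{\|v\|_2^2}=k^{\,b(\frac12-\frac1q)-\frac a2-\frac1q+o(1)}.$$
As $d\to\infty$, the exponent tends to $\frac{n-2}2-\frac{n-1}q$, which is positive. Now use (15) and the closed graph theorem.

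For part 3, we have $v=z_2^{d-1}w^k$. Put $v_1=z_1v$. By orthogonality of characters,
$$[P,\bar z_1]v_1=c_kv-\bar z_1v_1,\qquad c_k=\|v_1\|_2^2/\|v\|_2^2 .$$
Since $|z_1|<1$, it suffices to show that $c_k\|v\|_p/\|v_1\|_p\to\infty$. Lemma 4 gives $c_k=k^{-d^{-2}+o(1)}$. With $t=2/p<1$, it also gives $\|v\|_p/\|v_1\|_p=k^{(e_1-e_0)/2+o(1)}$, where
$$e_0=1-(1-t)b,\qquad e_1=\min\{1+d^{-2}-(1-t)a,\ \ 2-d^{-1}-(1-t)b\}.$$
As $d\to\infty$, we have $e_0\to t$ and $e_1\to1$. Hence $(e_1-e_0)/2-d^{-2}>0$ for large $d$. ♠

## IV. The Cauchy–Riemann equations

A relation among residues also obstructs the solution of $\bar\partial U=\Phi$. We construct a smooth function that is nearly holomorphic but has a residue on only one branch of a curve.

**Proof of Theorem 4.** Fix an integer $d>4p/(p-2)$. Put
$$h=z_1^d-z_2^d,\qquad\phi=|h|^2+|z_2|^{2d^2},\qquad D=\{|w|^2+\phi(z)<1\}.$$
As in Section III, $D$ is smoothly bounded, pseudoconvex and of finite type, and (14) holds on $D$.

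Suppose that every closed $(0,1)$ form in $L^p(D)$ has a solution in $L^p(D)$. By the open mapping theorem we can then always choose the solution so that
$$\|U\|_p\lesssim\|\Phi\|_p.\tag{19}$$

Let $\chi_1$ be a cut-off function on $\mathbf C$ that equals one near $1$. Take its support in a small disc containing neither $0$ nor any other $d$-th root of unity. Let $\chi_2$ be smooth, equal to zero on $[0,1]$ and to one on $[2,\infty)$. For a large integer $k$, put $\epsilon=k^{-1/2}$ and
$$\varphi(z)=z_2^{d-2}\,\chi_1(z_1/z_2)\,\chi_2(\epsilon^{-1/d}|z_2|),\qquad\Phi=\bar\partial(\varphi w^k).$$

On the support of $\bar\partial\varphi$ we have $|z_1|\approx|z_2|$ and $|\bar\partial\varphi|\lesssim|z_2|^{d-3}$. At each point of that support, either $|z_2|\le2\epsilon^{1/d}$ or $|h|\gtrsim|z_2|^d$. In both cases $(1-\phi)^{kp/2}\lesssim\exp(-ck|z_2|^{2d})$. By (14) and scaling,
$$\|\Phi\|_p\lesssim k^{-1/p}\,\epsilon^{1-3/d}.\tag{20}$$

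Now let $\bar\partial U=\Phi$. The component of $U$ of frequency $k$ under rotation of $w$ is $(\varphi+g)w^k$, where $g$ is holomorphic on $\{\phi<1\}$. Its $L^p$ norm is at most $\|U\|_p$. Put $r=\epsilon^{1/d^2}$ and
$$T=\{|h|<\epsilon,\ r<|z_2|<2r\},\qquad T'=\{(t,z_2):|t|<\epsilon,\ r<|z_2|<2r\}.$$
The map $(h,z_2)$ is an unramified $d$-sheeted covering from $T$ to $T'$. On each sheet $z_1/z_2$ tends uniformly to a $d$-th root of unity as $k\to\infty$. For a function $\psi$ on $T$ define
$$\Lambda\psi(t,z_2)=z_2\sum_{z_1^d=z_2^d+t}\frac{\psi(z_1,z_2)}{z_1^{d-1}}.$$

The sum defining $\Lambda g$ is a constant multiple of the trace of $g\,dz$. It is therefore holomorphic on the whole bidisc $|t|<\epsilon$, $|z_2|<2r$. Because of the factor $z_2$, the mean of $\Lambda g$ over $T'$ is zero. On the other hand, $\varphi$ equals $z_2^{d-2}$ on one sheet and vanishes on the others, so $\Lambda\varphi\to1$ uniformly. Hence the mean of $|\Lambda(\varphi+g)|$ over $T'$ is at least $1/2$ for large $k$.

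The Jacobian of the covering has modulus comparable to $r^{d-1}$. It follows that the mean of $|\varphi+g|$ over $T$ is $\gtrsim r^{d-2}\ge\epsilon^{1/d}$, and that the volume of $T$ is $\approx\epsilon^2r^{4-2d}\ge\epsilon^2$. Also $\phi\lesssim1/k$ on $T$. Hölder's inequality and (14) now give
$$\|U\|_p\gtrsim k^{-1/p}\,\epsilon^{1/d+2/p}.\tag{21}$$

Our choice of $d$ makes $1/d+2/p<1-3/d$. Thus (20) and (21) contradict (19) as $k\to\infty$. ♠

## References

[BS] D. Barrett and S. Şahutoğlu, Irregularity of the Bergman projection on worm domains in $\mathbf C^n$, Michigan Math. J. 61 (2012), 187–198.

[BCEM] C. Bender, D. Chakrabarti, L. Edholm and M. Mainkar, $L^p$-regularity of the Bergman projection on quotient domains, Canad. J. Math. 74 (2022), 732–772.

[C] D. Catlin, Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains, Annals of Math. 126 (1987), 131–191.

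[CD] D. W. Catlin and J. P. D'Angelo, Positivity conditions for bihomogeneous polynomials, Math. Research Letters 4 (1997), 555–567.

[ChD] P. Charpentier and Y. Dupain, Estimates for the Bergman and Szegő projections for pseudoconvex domains of finite type with locally diagonalizable Levi form, Publ. Mat. 50 (2006), 413–446.

[DF] K. Diederich and J. E. Fornaess, Pseudoconvex domains with real-analytic boundary, Annals of Math. 107 (1978), 371–384.

[Du] Y.-H. Du, Failure of bounded $\bar\partial$-solvability on pseudoconvex domains of finite type, arXiv:2611.03127 (2026).

[EM] L. D. Edholm and J. D. McNeal, Bergman subspaces and subkernels: degenerate $L^p$ mapping and zeroes, J. Geom. Anal. 27 (2017), 2658–2683.

[FS] J. E. Fornaess and N. Sibony, On $L^p$ estimates for $\bar\partial$, Proc. Sympos. Pure Math. 52, Part 3 (1991), 129–163.

[GH] P. Griffiths and J. Harris, Principles of Algebraic Geometry, Wiley, New York, 1978.

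[He] G. Herbort, Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\mathbf C^3$ of finite type, Manuscripta Math. 45 (1983), 69–76.

[Ho] L. Hörmander, An Introduction to Complex Analysis in Several Variables, third edition, North-Holland, Amsterdam, 1990.

[L] R. Lazarsfeld, Positivity in Algebraic Geometry II, Springer, Berlin, 2004.

[MS] J. D. McNeal and E. M. Stein, Mapping properties of the Bergman projection on convex domains of finite type, Duke Math. J. 73 (1994), 177–199.

[NRSW] A. Nagel, J.-P. Rosay, E. M. Stein and S. Wainger, Estimates for the Bergman and Szegő kernels in $\mathbf C^2$, Annals of Math. 129 (1989), 113–149.

[PS] D. H. Phong and E. M. Stein, Estimates for the Bergman and Szegő projections on strongly pseudo-convex domains, Duke Math. J. 44 (1977), 695–704.

[SH] I. Swanson and C. Huneke, Integral Closure of Ideals, Rings, and Modules, Cambridge University Press, 2006.

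[Z1] Y. E. Zeytuncu, $L^p$ regularity of weighted Bergman projections, Trans. Amer. Math. Soc. 365 (2013), 2959–2976.

[Z2] Y. E. Zeytuncu, A survey of the $L^p$ regularity of the Bergman projection, Complex Anal. Synerg. 6 (2020).
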